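\documentclass[onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\mmse}{mmse}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{On the Gaussian Multiple Description and Vacationing CEO Problems: Rigidity and Uncomputability of the Sum Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the multiple description problem for a scalar memoryless Gaussian source under squared error, and the vacationing-CEO problem that contains it. For a fixed and sufficiently large number of descriptions, we show that the minimum sum rate is not a computable function of the distortion constraints. If the number of descriptions may vary, no algorithm approximates the sum rate within a factor $1+c$, for an absolute constant $c>0$. The main tool is a converse which shows, for a class of distortion constraints, that every nearly optimal code determines a family of nearly orthogonal decompositions of the source space.
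\end{abstract}

\section{Introduction}

In multiple description (MD) coding, a source is represented by $L$ packets, and each subset of the packets must reproduce it to a prescribed distortion. For the Gaussian source with $L=2$, Ozarow \cite{Ozarow} proved that the scheme of El Gamal and Cover \cite{EGC} is optimal. The extension to general $L$ has been open since then. Exact results are known for individual and central receivers \cite{WV,Chen} and for tree-structured receivers \cite{XCW}, and the symmetric problem is solved up to a constant gap \cite{TMD}. Inner bounds have been improved repeatedly \cite{VKG,PPR,TC,SP}. For finite alphabets, the Zhang--Berger bound was recently shown not to be tight \cite{BCL}.

Soundararajan, Wagner and Vishwanath \cite{SWV} introduced a distributed form of the problem, related to that of \cite{CB}. Two encoders observe the source in noise and send one packet each in every time period. A CEO misses the packets sent while she is on vacation, and her schedule is not known in advance. For two periods and a range of distortions, \cite{SWV} expresses the sum rate as an optimization over Gaussian test channels. Without observation noise, the problem with $L$ periods is the MD problem with $L$ descriptions.

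The aim of this line of work is a formula for the optimal rates that is valid for all distortion constraints. We prove that, once $L$ exceeds an absolute constant, no such formula can be evaluated by an algorithm. This excludes, for example, any optimization of mutual informations over a bounded number of jointly Gaussian auxiliaries, with or without time sharing.

Undecidability is known for the solvability of network coding instances \cite{Li}, and uncomputability for the values of nonlocal games, by $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY}. We use the latter in the form given by Culf and Mastel \cite{CM}; see also \cite{Harris}. The closest precedent for a result of fixed size is \cite{FMS}, on exact membership in sets of quantum correlations. The difficulty in our setting is that a white scalar source with squared error offers no matrices in which a game could be written. They have to be extracted from an arbitrary nonlinear code. Our lower bound does this by imposing together the two extreme regimes of Ozarow's theorem for a unit-variance source, $D_1+D_2=1+D_0$ and $1/D_0=1/D_1+1/D_2-1$.

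Section \ref{sec:prob} contains the model and the results. The coding scheme is given in Section \ref{sec:ach} and the converse in Section \ref{sec:lb}. Section \ref{sec:eq} shows that deciding whether the two meet is as hard as the halting problem.

\subsection{Notation}
Logarithms are natural and $\dagger$ denotes the transpose. For random vectors in $\mathbb{R}^n$ we write $\ip{a}{b}=\frac1n\E[a^\dagger b]$, $\|a\|^2=\ip{a}{a}$ and $\mmse(a|Y)=\|a-\E[a|Y]\|^2$. \emph{Entropies, mutual informations and divergences are divided by the blocklength $n$.} For a real $d\times d$ matrix $M$, let $\tau(M)=\frac1d\operatorname{tr}M$ and $\|M\|_2^2=\tau(M^\dagger M)$. Projections are orthogonal projections, and a contraction has operator norm at most one. For symmetric $M$, $[M]$ is the spectral projection onto the eigenvalues above $1/2$.

\section{Problem Statement and Main Results}\label{sec:prob}

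Let $S\sim\mathcal{N}(0,I_n)$. Encoder $k\in\{1,2\}$ observes $X_k=S+N_k$, where $N_k\sim\mathcal{N}(0,\sigma^2I_n)$ and $S,N_1,N_2$ are independent. In period $l\in\{1,\dots,L\}$ it sends a finite-valued packet $C_{kl}=f_{kl}(X_k)$. We call $C_l=(C_{1l},C_{2l})$ the $l$th description. Its rate is $\frac1n\log$ of the size of its alphabet. A code meets the constraints $D=(D_A)$ if
\[
\mmse\big(S\,|\,C_l,\ l\in A\big)\le D_A\qquad\text{for all nonempty }A\subseteq\{1,\dots,L\}.
\]
The sum rate $R(D;\sigma^2)$ is the infimum of the total rate over all $n$ and all such codes. When $\sigma=0$ the encoders can be merged, so $R(D;0)$ is the sum rate of the quadratic Gaussian MD problem.

\begin{theorem}\label{thm:fixed}
There is an integer $L_0$ with the following property. For each fixed $L\ge L_0$, no algorithm, given rational $D_A\in[\frac13,1]$ and rational $\epsilon>0$, always returns a number within $\epsilon$ of $R(D;0)$. The same holds for $R(D;\sigma^2)$ when a rational $\sigma^2\in(0,\frac12)$ is part of the input.
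\end{theorem}

If $L$ may vary, then the accuracy, the noise variance and the distortion levels can all be fixed.

\begin{theorem}\label{thm:gap}
There are absolute constants $c,\sigma_0>0$ and an algorithm that maps a Turing machine to an integer $m$ and constraints $D_A\in\{\frac13,\frac12,\frac56,1\}$ on $L=6m$ descriptions, such that for all $0\le\sigma\le\sigma_0$:
\begin{enumerate}
\item if the machine halts, then $R(D;0)=m\log2$ and $R(D;\sigma^2)\le(1+c)m\log 2$;
\item if it does not halt, then $R(D;\sigma^2)\ge(1+2c)m\log2$.
\end{enumerate}
\end{theorem}

Both theorems concern the following constraints. A \emph{frame system of order $m$} is a finite set $\cV$ with a nonempty family of nonempty subsets, called frames, such that every frame belongs to a partition of $\cV$ into exactly $m$ frames. To each $v\in\cV$ we attach two descriptions $C_v$ and $\bar C_v$, so that $L=2|\cV|$. A \emph{transversal} of a frame $F$ consists of one of $C_v,\bar C_v$ for each $v\in F$. For $p\in[0,1]^{\cV}$, the constraints $D^p$ require distortion at most
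\begin{align*}
1-p_v/2&\quad\text{from $C_v$ alone and from $\bar C_v$ alone},\\
1/2&\quad\text{from each transversal of each frame},\\
1/3&\quad\text{from all $2|F|$ descriptions of each frame $F$}.
\end{align*}
All other $D_A$ equal $1$. We call $p$ \emph{realizable} if for every $\eta>0$ there are real projection matrices $(P_v)_{v\in\cV}$ of a common size with
\begin{equation}\label{eq:real}
\Big\|\sum_{v\in F}P_v-I\Big\|_2\le\eta\ \text{ for all frames }F,\qquad \tau(P_v)\ge p_v-\eta\ \text{ for all }v.
\end{equation}
Projections that share no frame need not commute, even approximately.

\begin{theorem}\label{thm:equiv}
Suppose that $\sum_{v\in F}p_v=1$ for every frame. Then $R(D^p;0)\ge m\log 2$, with equality if and only if $p$ is realizable.
\end{theorem}

We will use three elementary facts, proved in Appendix \ref{app:round}.

\begin{lemma}\label{lem:round}
(a) For projections $P_1,\dots,P_k$ and $i\ne j$, $\|P_iP_j\|_2^2\le\|\sum_lP_l-I\|_2$.

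(b) For projections $P,Q$ there is a projection $Q'$ with $PQ'=0$ and $\|Q'-Q\|_2\le4\|PQ\|_2$.

(c) If $M,M'\succeq0$, then $\|M-[M]\|_2^2\le2\|M+M'-I\|_2^2+2\tau(MM')$.
\end{lemma}

\section{Achievability}\label{sec:ach}

\begin{lemma}\label{lem:ach}
If $p$ is realizable and $\sigma^2<\frac12$, then $R(D^p;\sigma^2)\le m\log\dfrac{2-\sigma^2}{1-2\sigma^2}$.
\end{lemma}

The scheme that proves the lemma uses only Encoder 1. Fix $d\times d$ projections satisfying (\ref{eq:real}), and let them act on consecutive blocks of $d$ source symbols.

\subsection{Encoding}
Let $\theta=\sigma^2/(1+\sigma^2)<\frac13$ and
\[
\beta=\frac{1-3\theta}{2-3\theta}=\frac{1-2\sigma^2}{2-\sigma^2}.
\]
In an orthonormal basis of the range of $P_v$, the vector $P_v\E[S|X_1]$ consists of $n\tau(P_v)$ independent Gaussian symbols of variance $1-\theta$. We encode them into $C_v,\bar C_v$ by the code of \cite{EGC} with independent test channel noises. Per encoded symbol, it approaches rate $\frac12\log\frac1\beta$ for each description, side distortion $(1-\theta)\beta$ and central distortion $(1-\theta)\beta/(2-\beta)$. As estimates of the corresponding symbols of $P_vS$, the reconstructions therefore approach the distortions
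\[
\theta+(1-\theta)\beta\le\tfrac12,\qquad \theta+(1-\theta)\frac{\beta}{2-\beta}=\tfrac13 .
\]
Since $\cV$ is a union of $m$ frames, $\sum_v\tau(P_v)\le m(1+\eta)$. The total rate is at most $m\log\frac1\beta+O(\eta)$.

\subsection{Decoding}
Let $\hat S_v$ be the conditional mean of $P_vS$ given the available descriptions of $v$, and let $e_v=P_vS-\hat S_v$. A receiver with one description outputs $\hat S_v$ and has distortion at most $1-\tau(P_v)/2+O(\eta)$. A receiver associated with a frame $F$ outputs $\sum_{v\in F}\hat S_v$, with error $(I-\sum_{v\in F}P_v)S+\sum_{v\in F}e_v$. Each $e_v$ lies in the range of $P_v$ and has covariance at most $I$. By Lemma \ref{lem:round}(a),
\[
|\ip{e_v}{e_{v'}}|=|\ip{e_v}{P_vP_{v'}e_{v'}}|\le\|P_vP_{v'}\|_2\le\sqrt\eta\qquad(v\ne v').
\]
Thus all constraints hold up to $O(\sqrt\eta)$. To meet them exactly, we use for a fraction $O(\sqrt\eta)$ of the time a fixed code in which every single description gives distortion below $\frac13$. Letting $\eta\to0$ proves Lemma \ref{lem:ach}.

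\section{Lower Bound}\label{sec:lb}

In this section a description is any finite-valued random variable jointly distributed with $S$. The results therefore hold for every $\sigma$. We use the entropy power inequality (EPI) and two other standard tools. Talagrand's inequality \cite{Talagrand} states that a law at divergence $\kappa$ from $\mathcal{N}(\mu,tI_n)$ can be coupled to it with normalized mean squared distance at most $2t\kappa$. The I-MMSE identity \cite{GSV} implies that, if $G$ is standard Gaussian and independent of a finite-valued pair $(w,B)$, and $Y=w+G/\sqrt\gamma$, then
\begin{equation}\label{eq:immse}
\frac{d}{d\gamma}I(B;Y)=\frac12\big\|\E[w|Y,B]-\E[w|Y]\big\|^2 .
\end{equation}

\begin{lemma}\label{lem:info}
Let $V$ be a random vector with $\mmse(V|Y)=\mu$ and $h(V|Y)\ge\frac12\log(2\pi e\mu)-\kappa$. For finite-valued $B,B'$,
\[
\big\|\E\big[\E[V|Y,B]\,\big|\,Y,B'\big]-\E[V|Y]\big\|^2\le2\mu\big(\kappa+I(B;B'|Y)\big).
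\]
\end{lemma}
\begin{proof}
Draw $V'$ from the law of $V$ given $(Y,B)$, conditionally independently of $B'$. Then $(V',Y)$ has the law of $(V,Y)$, and the left side equals $\mu-\mmse(V'|Y,B')$. By data processing, $h(V'|Y,B')\ge h(V|Y)-I(B;B'|Y)$. The maximum entropy bound gives $\mmse(V'|Y,B')\ge\mu e^{-2\kappa-2I(B;B'|Y)}$, and the claim follows from $1-e^{-x}\le x$.
\end{proof}

We now attach a projection to each description. Let $0<\delta\le2^{-8}$ and $s=\delta^{1/8}$, and let $\gamma$ be uniform on $[2-2s,2-s]$ and independent of everything else. For a description $C$, put $u=\E[S|C]$ and
\[
\varphi(y)=\E[u\,|\,u+G/\sqrt\gamma=y],
\]
where $G$ is an independent standard Gaussian vector and $\gamma$ is treated as known. The map $\varphi$ is smooth and bounded, with bounded Jacobian
\begin{equation}\label{eq:jac}
\nabla\varphi(y)=\gamma\Cov(u\,|\,u+G/\sqrt\gamma=y)\succeq0 .
\end{equation}
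Define the random $n\times n$ matrices
\[
M_C=2\,\E\big[\nabla\varphi(u+G/\sqrt\gamma)\,\big|\,C,\gamma\big],\qquad P_C=[M_C].
\]
These do not refer to any frame containing $C$. The following lemma is the main step of the paper.

\begin{lemma}\label{lem:rigid}
Let $C_1,\bar C_1,\dots,C_k,\bar C_k$ be descriptions and $u_i=\E[S|C_i]$. Suppose that
\begin{enumerate}
\item every transversal $T$ has $\mmse(S|T)\le\frac12$, and the entropies of its members sum to at most $\frac12\log2+\delta$;
\item the $2k$ descriptions together give distortion at most $\frac13$;
\item $\sum_i\|u_i\|^2\ge\frac12-\delta$.
\end{enumerate}
Then, with implied constants depending only on $k$,
\[
\E\Big\|\sum_iP_{C_i}-I\Big\|_2^2=O(\delta^{1/32}),\qquad \E\,\tau(P_{C_i})=2\|u_i\|^2+O(\delta^{1/64}).
\]
\end{lemma}

\begin{proof}
Write $C=(C_1,\dots,C_k)$ and $w=\sum_iu_i$. For $A\subseteq K=\{1,\dots,k\}$ let $C_A=(C_i)_{i\in A}$, and abbreviate $K\setminus\{i\}$ to $-i$.

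\emph{Step 1: the source is close to $w$ plus independent Gaussian noise.} We have
\[
\tfrac12\log2\le I(S;C)\le H(C)\le\sum_iH(C_i)\le\tfrac12\log2+\delta .
\]
Hence, using Lemma \ref{lem:info} with $V=S$ and $Y$ constant,
\begin{equation}\label{eq:indep}
I(C_i;C_{-i})\le\delta,\qquad\|\E[u_i|C_{-i}]\|^2\le2\delta .
\end{equation}
So $\ip{u_i}{u_j}=O(s^4)$ for $i\ne j$, and $\|S-w\|^2=1-\sum_i\|u_i\|^2+O(s^4)\le\frac12+O(s^4)$. The average divergence of the law of $S$ given $C$ from $\mathcal{N}(w,\frac12I)$ equals
\[
I(S;C)-\tfrac12\log2+\|S-w\|^2-\tfrac12 .
\]
It is nonnegative and at most $O(s^4)$. In particular $\|S-w\|^2$ and $\|w\|^2$ are both $\frac12+O(s^4)$. Apply Talagrand's inequality for each value of $C$. On an extension of the probability space we obtain a standard Gaussian $G_0$, independent of $C$, such that
\[
\tilde S=w+G_0/\sqrt2\quad\text{satisfies}\quad\|S-\tilde S\|=O(s^2).
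\]
Let $f$ be the density of $\tilde S$. The Hessian of $-\log f$ is at most $2I$, and its gradient at $\tilde S$ is $\sqrt2\,\E[G_0|\tilde S]$. As in \cite{PW}, this gives
\begin{equation}\label{eq:ent}
\tfrac12\log2\pi e=h(S)\le-\tfrac1n\E\log f(S)\le h(\tilde S)+\sqrt2\|S-\tilde S\|+\|S-\tilde S\|^2=h(\tilde S)+O(s^2).
\end{equation}

\emph{Step 2: conditional independence.} Fix $\gamma\in[2-2s,2-s]$ and let $z=1/\gamma-1/2$, so that $s/4\le z\le s$. Following Ozarow \cite{Ozarow}, introduce
\[
Y=\tilde S+\sqrt z\,Z=w+G/\sqrt\gamma,
\]
where $Z$ is standard Gaussian and independent of all previous variables. The vector $G$ so defined is standard Gaussian and independent of $C$. By (\ref{eq:ent}), the EPI and $\|\tilde S\|^2=1+O(s^2)$,
\begin{equation}\label{eq:hY}
h(Y)=\tfrac12\log\big(2\pi e(1+z)\big)+O(s^2),\qquad h(\tilde S|Y)=\tfrac12\log\frac{2\pi ez}{1+z}+O(s^2).
\end{equation}
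Let $T,T'$ be complementary transversals. The distortion hypotheses hold for $\tilde S$ up to $O(s^2)$. Thus $h(Y|T)\le\frac12\log(2\pi e(\frac12+z))+O(s^2)$, and
\[
H(T|Y)=H(T)-h(Y)+h(Y|T)\le\tfrac12\log\frac{1+2z}{1+z}+O(s^2).
\]
The same bound holds for $T'$. The estimator $(3z\E[\tilde S|T,T']+Y)/(1+3z)$ of $\tilde S$ has squared error at most $\frac{z}{1+3z}(1+O(s^2))$. Therefore
\[
H(T,T'|Y)\ge h(\tilde S|Y)-h(\tilde S|Y,T,T')\ge\tfrac12\log\frac{1+3z}{1+z}-O(s^2).
\]
The terms of first order in $z$ cancel:
\[
I(T;T'|Y)\le\tfrac12\log\frac{(1+2z)^2}{(1+z)(1+3z)}+O(s^2)=O(s^2).
\]
For disjoint $A,B\subseteq K$, we can choose $T$ to contain $C_A$ and $T'$ to contain $C_B$. Hence
\begin{equation}\label{eq:cond}
I(C_A;C_B|Y)=O(s^2).
\end{equation}
The descriptions $\bar C_i$ are not needed again.

\emph{Step 3: the estimates are additive.} The estimator $Y/(1+z)$ of $\tilde S$ has squared error $\frac z{1+z}(1+O(s^2))$. By (\ref{eq:hY}) and the maximum entropy bound, so does the optimal estimator. Thus $\|\E[\tilde S|Y]-Y/(1+z)\|^2=O(s^3)$. We also have the exact identity
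\begin{equation}\label{eq:lin}
\E[\tilde S|Y,C]=\gamma z\,w+\tfrac\gamma2Y .
\end{equation}
Conditioning it on $Y$ and dividing by $\gamma z\ge s/4$ gives
\begin{equation}\label{eq:wY}
\Big\|\E[w|Y]-\frac{Y}{2(1+z)}\Big\|^2=O(s).
\end{equation}
Let $\rho_A=\E[w|Y,C_A]-\E[w|Y]$. By (\ref{eq:lin}), $\gamma z\rho_A=\E[\tilde S|Y,C_A]-\E[\tilde S|Y]$. Lemma \ref{lem:info} applies to $V=\tilde S$ with $\mu=O(s)$ and $\kappa=O(s^2)$. With (\ref{eq:cond}) it gives $\|\E[\rho_A|Y,C_B]\|^2=O(s)$ for disjoint $A,B$, so
\begin{equation}\label{eq:orth}
\ip{\rho_A}{\rho_B}=O(s^{1/2}).
\end{equation}
Now $\ip{\rho_{A\cup B}}{\rho_A}=\|\rho_A\|^2$, and
\[
I(C_A;C_B|Y)=I(C_A;C_B)+I(C_{A\cup B};Y)-I(C_A;Y)-I(C_B;Y).
\]
It follows from (\ref{eq:immse}) that
\[
\|\rho_{A\cup B}-\rho_A-\rho_B\|^2=2\frac{d}{d\gamma}I(C_A;C_B|Y)+2\ip{\rho_A}{\rho_B}.
\]
By (\ref{eq:cond}), the derivative has average $O(s)$ over our interval of length $s$.

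From here on, $\gamma$ is random, all conditional expectations are also conditioned on $\gamma$, and norms and inner products include the average over $\gamma$. We write $\approx$ when two numbers, or two vectors in norm, differ by $O(s^{1/4})$. We have shown that
\begin{equation}\label{eq:add}
\rho_{A\cup B}\approx\rho_A+\rho_B\qquad\text{for disjoint }A,B.
\end{equation}

\emph{Step 4: the individual estimators.} Let $\varphi_i$ be the map associated with $C_i$, and put
\[
a_i=\varphi_i(u_i+G/\sqrt\gamma),\qquad b_i=\E[u_i|Y,C_{-i}]=\E[u_i\,|\,u_i+G/\sqrt\gamma,\ C_{-i}].
\]
By (\ref{eq:indep}), $0\le I(C_{-i};u_i+G/\sqrt\gamma)\le\delta$ for each value of $\gamma$. Averaging (\ref{eq:immse}) gives $\|a_i-b_i\|^2\le2\delta/s$, so $a_i\approx b_i$. By (\ref{eq:add}),
\[
u_i-b_i=w-\E[w|Y,C_{-i}]=\rho_K-\rho_{-i}\approx\rho_{\{i\}} .
\]
Summing over $i$ and using (\ref{eq:add}) and (\ref{eq:wY}), we get
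\begin{equation}\label{eq:sum}
\sum_ia_i\approx w-\rho_K=\E[w|Y]\approx\tfrac12\big(w+G/\sqrt\gamma\big).
\end{equation}
For $i\neq j$ we have $\ip{b_i}{u_j}=\ip{u_i}{u_j}\approx0$. So (\ref{eq:orth}) gives
\begin{equation}\label{eq:aa}
\ip{a_i}{a_j}\approx\ip{u_i-b_i}{u_j-b_j}\approx\ip{\rho_{\{i\}}}{\rho_{\{j\}}}\approx0 .
\end{equation}

\emph{Step 5: extracting the matrices.} Given $(C,\gamma)$, expand $a_i=\sum_{r\ge0}a_i^{(r)}$ into Hermite components of degree $r$ in $G$. Gaussian integration by parts gives $a_i^{(1)}=M_iG/(2\sqrt\gamma)$, where $M_i=M_{C_i}$. The components of (\ref{eq:sum}) of degree one and of higher degree give
\begin{equation}\label{eq:M}
\E\Big\|\sum_iM_i-I\Big\|_2^2\approx0,\qquad\sum_{r\ge2}\Big\|\sum_ia_i^{(r)}\Big\|^2\approx0 .
\end{equation}
Since $a_j^{(0)}$ is a function of $(C_j,\gamma)$, (\ref{eq:indep}) gives, for $i\ne j$,
\[
\ip{a_i^{(0)}}{a_j^{(0)}}=\ip{a_i}{a_j^{(0)}}\approx\ip{b_i}{a_j^{(0)}}=\ip{u_i}{a_j^{(0)}}\approx0 .
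\]
Let $c_r=\sum_{i\ne j}\ip{a_i^{(r)}}{a_j^{(r)}}$ and $q(t)=\sum_{r\ge1}c_rt^r$. The last display and (\ref{eq:aa}) show that $q(1)\approx0$.

We next use the positivity argument behind Hu's correlation inequality for convex functions \cite{Hu}. Let $G_t=tG+\sqrt{1-t^2}\,G'$, with $G'$ an independent copy of $G$. For $0<t<1$, Gaussian interpolation and (\ref{eq:jac}) give
\[
q'(t)=\sum_{i\ne j}\E\Big[\gamma^{-1}\tau\big(\nabla\varphi_i(u_i+G/\sqrt\gamma)\,\nabla\varphi_j(u_j+G_t/\sqrt\gamma)\big)\Big]\ge0 .
\]
Thus $q(\frac12)\le q(1)$. Also $c_r\le\|\sum_ia_i^{(r)}\|^2$. Therefore
\[
c_1=4q(\tfrac12)-q(1)+\sum_{r\ge2}(1-2^{2-r})c_r\le3q(1)+\sum_{r\ge2}\Big\|\sum_ia_i^{(r)}\Big\|^2\approx0 .
\]
On the other hand $c_1=\sum_{i\ne j}\E[\tau(M_iM_j)/(4\gamma)]$, and each trace is nonnegative. So $\E\,\tau(M_iM_j)\approx0$ for $i\ne j$. Lemma \ref{lem:round}(c), with $M'=\sum_{j\ne i}M_j$, now yields
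\begin{equation}\label{eq:MP}
\E\|M_i-P_{C_i}\|_2^2=O(s^{1/4})=O(\delta^{1/32}).
\end{equation}
Together with (\ref{eq:M}), this proves the first claim.

For the second, (\ref{eq:sum}) and (\ref{eq:aa}) give
\[
\|a_i\|^2\approx\Big\langle a_i,\sum_ja_j\Big\rangle\approx\tfrac12\ip{b_i}{Y}=\tfrac12\ip{u_i}{Y}\approx\tfrac12\|u_i\|^2 .
\]
By (\ref{eq:jac}) and $\gamma=2+O(s)$, we have $\E\,\tau(M_i)\approx4(\|u_i\|^2-\|a_i\|^2)\approx2\|u_i\|^2$. The claim follows from (\ref{eq:MP}).
\end{proof}

Consider a code that meets $D^p$. The \emph{excess} of a frame is the total rate of its $2|F|$ descriptions minus $\log2$. Every transversal has rate at least $\frac12\log2$, and its complement is also a transversal. So the excess is nonnegative, and a frame of excess at most $\delta$ satisfies hypotheses 1) and 2) of Lemma \ref{lem:rigid}. It satisfies 3) if $\sum_{v\in F}p_v\ge1-\delta$, because $\|\E[S|C_v]\|^2\ge p_v/2$.

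\begin{lemma}\label{lem:lb}
For every frame system of order $m$, $R(D^p;\sigma^2)\ge m\log2$. There is also a constant $K_0$, depending only on the system, with the following property. Let $0<\delta\le2^{-8}$, let $\sum_{v\in F}p_v\ge1-\delta$ for every frame, and suppose that $R(D^p;\sigma^2)<m\log2+\delta$. Then there are real projection matrices such that, for all $F$ and $v$,
\[
\Big\|\sum_{v\in F}P_v-I\Big\|_2\le K_0\delta^{1/64},\qquad|\tau(P_v)-p_v|\le K_0\delta^{1/64}.
\]
\end{lemma}
\begin{proof}
For any partition of $\cV$ into $m$ frames, the total rate is $m\log 2$ plus the sum of their excesses. This gives the first claim. It also shows that, in a code of total rate below $m\log2+\delta$, every frame has excess below $\delta$. So Lemma \ref{lem:rigid} applies to every frame, with the same random projections $P_{C_v}$. It gives $\E\,\tau(P_{C_v})\ge p_v-O(\delta^{1/64})$. Over a frame these expectations sum to $1+O(\delta^{1/64})$, while the $p_v$ sum to at least $1-\delta$. Hence $\E\,\tau(P_{C_v})=p_v+O(\delta^{1/64})$. Take the direct sum of many independent samples of the family $(P_{C_v})_v$. By the law of large numbers, some such direct sum has the stated properties.
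\end{proof}

\section{Equivalence of the Bounds and Uncomputability}\label{sec:eq}

Theorem \ref{thm:equiv} follows from Lemma \ref{lem:ach} with $\sigma=0$ and Lemma \ref{lem:lb} with $\delta\to0$. We now encode the halting problem in the question of whether these bounds meet.

A \emph{coloring} of a multigraph assigns to each vertex $x$ three projection matrices $Q_{x1},Q_{x2},Q_{x3}$ that sum to $I$, with one matrix size for all vertices. Its \emph{defect} is the average over the edges $xy$ of $\sum_a\|Q_{xa}Q_{ya}\|_2^2$. We quote the following theorem on entangled $3$-coloring.

\begin{theorem}[Culf and Mastel \cite{CM}]\label{thm:CM}
There are a constant $\epsilon_0>0$ and a computable map from Turing machines to finite multigraphs with the following properties. If the machine halts, there are colorings of arbitrarily small defect. If it does not, every coloring has defect at least $\epsilon_0$.
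\end{theorem}

Here we have written out the succinctly presented graph of \cite{CM} and represented its rational edge weights by multiple edges. Complex matrices can be replaced by real ones of twice the size.

For arbitrary symmetric contractions $Q_{xa}$, define
\[
\lambda_x=\Big\|\sum_aQ_{xa}-I\Big\|_2^2+\sum_a\|Q_{xa}^2-Q_{xa}\|_2^2,\qquad
\Phi(Q)=\operatorname*{avg}_{\text{edges }xy}\Big(\lambda_x+\lambda_y+\sum_a\|Q_{xa}Q_{ya}\|_2^2\Big).
\]
We have $\|Q_{xa}-[Q_{xa}]\|_2\le2\lambda_x^{1/2}$. By Lemma \ref{lem:round}(a,b), we can make $[Q_{x2}]$ orthogonal to $[Q_{x1}]$ and take the complement of their sum as the third projection. This moves each $Q_{xa}$ by $O(\lambda_x^{1/4})$, and so gives a coloring of defect $O(\Phi(Q)^{1/2})$. Hence there is an absolute rational $\epsilon_1>0$ such that
\begin{equation}\label{eq:sound}
\text{if the machine does not halt, then }\Phi(Q)\ge\epsilon_1\text{ for all symmetric contractions }Q_{xa}.
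\end{equation}

\subsection{Proof of Theorem \ref{thm:gap}}
For each edge $e=xy$ create three \emph{nodes}: a copy of $x$, a copy of $y$, and $e$ itself. Let $m$ be the number of nodes. Let $\cV$ consist of the pairs $(\text{node},a)$ with $a\in\{1,2,3\}$, and put $p_v=\frac13$. The three pairs of each node form a frame. In addition, for each edge $e=xy$, \emph{any} copies $x'$ of $x$ and $y'$ of $y$, and each $a$, we include the cross frame $\{(x',a),(y',a),(e,a)\}$. The node frames partition $\cV$, and the three node frames of $x',y',e$ can be exchanged for their three cross frames. So this is a frame system of order $m$.

Suppose that the machine halts, and take a coloring of small defect. After a direct sum over the cyclic shifts of the colors, every $Q_{xa}$ has normalized trace $\frac13$. Assign $Q_{xa}$ to $(x',a)$ for every copy $x'$ of $x$. By Lemma \ref{lem:round}(b), we can assign to $(e,a)$ a projection close to $I-Q_{xa}-Q_{ya}$. Since $\sum_a(I-Q_{xa}-Q_{ya})=I$, this shows that $p$ is realizable. Lemma \ref{lem:ach} then applies.

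Suppose that the machine does not halt and that some code has total rate at most $m\log2+m\delta^2$. For each vertex $x$ choose the copy $\hat x$ whose node frame has least excess. The total excess of the nodes $\hat x,\hat y,e$ has average at most $3\delta^2$ over the edges $e=xy$. It is therefore at most $\delta$ for all but a fraction $3\delta$ of the edges. For each of these edges, the three cross frames of $\hat x,\hat y,e$ have the same total excess, so Lemma \ref{lem:rigid} applies to all six frames. Let $Q_{xa}$ be the random projection attached to the description $C_{(\hat x,a)}$. Lemmas \ref{lem:rigid} and \ref{lem:round}(a) give $\E\,\Phi(Q)=O(\delta^{1/64})$ with an absolute constant. This contradicts (\ref{eq:sound}) if $\delta$ is a small enough absolute constant.

Take $c=\delta^2/(2\log2)$, and choose $\sigma_0$ so that the bound of Lemma \ref{lem:ach} is at most $(1+c)m\log2$. This proves Theorem \ref{thm:gap}.

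\subsection{A fixed system of equations}
To keep $L$ fixed, we store the graph in the digits of the distortion constraints. The first step is that frames can express any polynomial equations.

\begin{lemma}\label{lem:enc}
Consider finitely many polynomial equations, with rational coefficients, in noncommuting unknowns and their transposes. Let each unknown be declared either a projection or a contraction. There is a frame system in which each projection unknown is represented by one $P_v$, and each contraction unknown by a rational polynomial in the $P_v$ that is a contraction for all projections $P_v$, such that:

(a) if projections on a real Hilbert space satisfy $\sum_{v\in F}P_v=I$ for all frames, the represented operators solve the equations;

(b) if real matrices of the declared types solve the equations up to $\eta$ in $\|\cdot\|_2$, there are projection matrices with $\|\sum_{v\in F}P_v-I\|_2=O(\eta)$ for all frames, in which each projection unknown keeps its normalized trace.
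\end{lemma}

The proof is in Appendix \ref{app:enc}. We apply the lemma to one system, which does not depend on the graph. Its unknowns are projections $E,\Theta,Q_1,Q_2,Q_3,B_0,\dots,B_7,N,N',N''$ and contractions $U,V,H,W,K_1,\dots,K_4$. We call
\[
(A_0,\dots,A_6)=(V,\,V^\dagger,\,E,\,I-E,\,Q_1,\,Q_2,\,Q_3)
\]
the \emph{letters}. The equations state that $U$ and $V$ are orthogonal, that $H$ is symmetric and commutes with every $B_\ell$, that $U$ and $\Theta$ commute with every letter, and that
\begin{gather}
Q_1+Q_2+Q_3=I,\qquad \textstyle\sum_\ell B_\ell=I,\qquad N=E\Theta,\nonumber\\
U^\dagger HU=22H-\textstyle\sum_{\ell=0}^73\ell B_\ell,\label{eq:digit}\\
U^\dagger WUB_\ell=A_\ell WB_\ell\ \ (\ell\le6),\qquad U^\dagger WUB_7=B_7,\qquad WB_7=0,\qquad WN=N,\label{eq:reg}\\
NHN-N'=K_1K_2-K_2K_1,\qquad NH^2N-N''=K_3K_4-K_4K_3.\label{eq:mom}
\end{gather}
Informally, $U$ advances a clock, (\ref{eq:digit}) reads one digit of $H$ at each step, and $W$ multiplies the letters named by these digits. The digit $\ell=7$ tests that the product is zero and resets it.

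Given a multigraph on the vertices $0,\dots,g-1$, list the words
\begin{equation}\label{eq:words}
(I-E)\,V^{\dagger x}Q_aV^xE\quad\text{for all }x,a,\qquad V^{\dagger x}Q_aV^x\,V^{\dagger y}Q_aV^yE\quad\text{for all edges $xy$ and all }a,
\end{equation}
where $V^{\dagger x}=(V^\dagger)^x$. Write down the indices of the letters of each word from right to left, followed by $7$. Concatenate these into a string $\ell_0\dots\ell_{T-1}$ and extend it periodically. Define the rational numbers
\[
h_t=\sum_{j\ge0}3\ell_{t+j}\,22^{-j-1}\in[0,1],\qquad\alpha=h_0,\qquad\nu=\frac1{gT}.
\]
Then $22h_t=3\ell_t+h_{t+1}$. Let $\Omega_0=I$, and let $\Omega_{t+1}=A_{\ell_t}\Omega_t$ if $\ell_t\le6$ and $\Omega_{t+1}=I$ otherwise. The products $\Omega_t$ with $\ell_t=7$ are exactly the words (\ref{eq:words}). The graph will enter only through the conditions
\begin{equation}\label{eq:target}
\tau(N)=\nu,\qquad\tau(N')=\nu\alpha,\qquad\tau(N'')=\nu\alpha^2 .
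\end{equation}

\begin{lemma}\label{lem:univ}
(a) If the graph has colorings of arbitrarily small defect, then for every $\eta>0$ there are matrices of the declared types that satisfy (\ref{eq:target}) and solve the system up to $\eta$.

(b) Consider an exact solution in an algebra of Hilbert space operators with a faithful tracial state $\tau$ satisfying (\ref{eq:target}). Then the operators $Q_{xa}=NV^{\dagger x}Q_aV^xN$ are projections with $\sum_aQ_{xa}=N$, and $Q_{xa}Q_{ya}=0$ for every edge $xy$.
\end{lemma}
\begin{proof}
(a) Take a coloring $(Q_{xa})$ on $\mathbb{R}^d$. By taking copies of it, we may assume that $\alpha d$ and $\alpha^2d$ are integers. Work on $\mathbb{R}^T\otimes\mathbb{R}^g\otimes\mathbb{R}^d$. On the first factor, let $U$ be the cyclic shift $t\mapsto t+1$ and $H=\operatorname{diag}(h_t)$, and let $\Theta$ and $B_\ell$ project onto the coordinates $t=0$ and $\{t:\ell_t=\ell\}$. On the second factor, let $V$ be the cyclic shift $x\mapsto x+1$, and let $E$ project onto $x=0$. Put $Q_a=\bigoplus_xQ_{xa}$ and $W=\bigoplus_t\Omega_t$. Let $N=E\Theta$, and let $N',N''$ be diagonal projections of ranks $\alpha d,\alpha^2d$.

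The left sides in (\ref{eq:mom}) are traceless diagonal matrices with entries in $[-1,1]$. The entries of such a matrix can be ordered so that all partial sums lie in $[-1,1]$. The matrix then equals $J-\Sigma J\Sigma^\dagger$, where $J$ is the diagonal matrix of partial sums and $\Sigma$ is a cyclic permutation. This is the commutator of the contractions $J\Sigma^\dagger$ and $\Sigma$. All equations now hold exactly except $WB_7=0$, whose error tends to zero with the defect.

(b) By (\ref{eq:mom}) and (\ref{eq:target}), $\tau(N(H-\alpha I)^2N)=0$. So $H\xi=h_0\xi$ for every $\xi$ in the range of $N$. Put $\xi_t=U^t\xi$ and suppose that $H\xi_t=h_t\xi_t$. By (\ref{eq:digit}),
\[
U^\dagger HU\,B_\ell\xi_t=\big(h_{t+1}+3(\ell_t-\ell)\big)B_\ell\xi_t .
\]
For $\ell\ne\ell_t$ the scalar has modulus at least $2$. As $H$ is a contraction, $B_\ell\xi_t=0$. Hence $B_{\ell_t}\xi_t=\xi_t$ and $H\xi_{t+1}=h_{t+1}\xi_{t+1}$, and by induction these hold for all $t$. A second induction, using (\ref{eq:reg}) and the commutation of $U$ with the letters, gives $W\xi_t=U^t\Omega_t\xi$. When $\ell_t=7$, the equation $WB_7=0$ gives $\Omega_t\xi=0$.

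Thus every word in (\ref{eq:words}) vanishes on the range of $N$. The projection $V^{\dagger x}Q_aV^x$ commutes with $\Theta$. By the first family of words, it maps the range of $N=E\Theta$ into that of $E$. So it leaves the range of $N$ invariant and commutes with $N$. The second family of words gives $Q_{xa}Q_{ya}=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fixed}}
Fix the frame system that Lemma \ref{lem:enc} assigns to these equations. Let $m$ be its order and $L_0=2|\cV|$. For larger $L$, every receiver that involves an additional description is left unconstrained. Given a Turing machine, compute its graph and the numbers $\alpha,\nu$.

We first need a computable error tolerance for Lemma \ref{lem:univ}(b). We obtain it from a tracial form of the moment hierarchy of \cite{NPA}. Regard all unknowns as polynomials in free symbols $x_v=2P_v-I$ subject only to $x_v=x_v^\dagger$ and $x_v^2=I$. Let $\Psi$ be the polynomial obtained from $\Phi$ by substituting $Q_{xa}=NV^{\dagger x}Q_aV^xN$, replacing $I$ by $N$ in $\lambda_x$, and replacing each $\|M\|_2^2$ by $M^\dagger M$. For $j\ge\deg\Psi$, consider real linear functionals $\tau$ on the polynomials of degree at most $2j$ that are invariant under $\dagger$ and satisfy
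\[
\tau(I)=1,\qquad\tau(ff')=\tau(f'f),\qquad\tau(f^\dagger f)\ge0\qquad(\deg f,\deg f'\le j).
\]
Call $j$ \emph{good} if $\tau(\Psi)<\epsilon_1\tau(N)$ for every such functional that satisfies (\ref{eq:target}) up to $1/j$ and has $\tau((\sum_{v\in F}P_v-I)^2)\le1/j$ for all frames. Whether $j$ is good is decidable, by Tarski's decision procedure for the real field.

Some $j$ is good. Otherwise, take a violating functional for each $j$. Its values on words lie in $[-1,1]$ by the Cauchy--Schwarz inequality, so a subsequence converges to a tracial state on all polynomials. In its GNS representation the trace is faithful, and the frame equations and (\ref{eq:target}) hold exactly. Lemmas \ref{lem:enc}(a) and \ref{lem:univ}(b) give $\tau(\Psi)=0$. But $\tau(\Psi)\ge\epsilon_1\nu>0$ in the limit, a contradiction. We can therefore find a good $j$ by search.

Choose a rational $\delta\in(0,2^{-8}]$ with $\delta+K_0\delta^{1/64}\le1/j$. List the finitely many $p\in[0,1]^{\cV}$ such that
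\begin{itemize}
\item the entries of $p$ are multiples of $\delta/|\cV|$;
\item $\sum_{v\in F}p_v\ge1-\delta$ for every frame;
\item the entries belonging to $N,N',N''$ are within $\delta$ of $\nu,\nu\alpha,\nu\alpha^2$.
\end{itemize}

Suppose that the machine halts. Lemmas \ref{lem:univ}(a) and \ref{lem:enc}(b) give projections that satisfy (\ref{eq:target}), with frame errors tending to zero. Any limit point of their vectors of traces is realizable and sums to one on each frame. Rounding it down gives a realizable $p$ in the list. For this $p$, $R(D^p;0)=m\log2$.

Suppose that the machine does not halt, and that $R(D^p;\sigma^2)<m\log2+\delta$ for some listed $p$. Since $j$ is good, the matrices of Lemma \ref{lem:lb} satisfy $\tau(\Psi)<\epsilon_1\tau(N)$. In particular $N\ne0$. The $Q_{xa}$ are symmetric contractions on the range of $N$, and on that space $\Phi(Q)=\tau(\Psi)/\tau(N)<\epsilon_1$. This contradicts (\ref{eq:sound}). So $R(D^p;\sigma^2)\ge m\log2+\delta$ for every listed $p$ and every $\sigma$.

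Evaluating $R(D^p;0)$ within $\delta/4$ for each listed $p$ would thus decide the halting problem. The same is true of $R(D^p;\sigma^2)$, if we choose a rational $\sigma^2>0$ for which the bound of Lemma \ref{lem:ach} is at most $m\log2+\delta/4$. This proves Theorem \ref{thm:fixed}.

\section{Conclusion}
For the constraints defined by a frame system, the point-to-point lower bound on the sum rate is tight exactly when a corresponding family of projections exists. It follows that the sum rates of the Gaussian MD and vacationing-CEO problems have no computable characterization, even for a fixed number of descriptions. The number $L_0$ produced by our construction is large, and we have not estimated it. Our results do not settle the MD problem with three descriptions, or the vacationing-CEO problem with two periods outside the regime of \cite{SWV}. It would be of interest to find the least $L$ at which computability fails.

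\appendices

\section{Proof of Lemma \ref{lem:round}}\label{app:round}
(a) We have $\sum_{j\ne i}\|P_iP_j\|_2^2=\tau\big(P_i(\sum_lP_l-I)\big)\le\|\sum_lP_l-I\|_2$.

(b) Let $M=(I-P)Q(I-P)$ and $Q'=[M]$. Then $PQ'=0$ and $\|M-Q\|_2\le2\|PQ\|_2$. For any projection $R$ we have $\|M-R\|_2^2=\tau(M^2)+\tau(R(I-2M))$, which is least at $R=[M]$. So $\|M-Q'\|_2\le\|M-Q\|_2$, and the triangle inequality applies.

(c) Work in an eigenbasis of $M$. Let $x$ be an eigenvalue and $y\ge0$ the corresponding diagonal entry of $M'$. If $x\le y$, then $x^2\le xy$. If $x>y$, then $(x-1)^2\le2(x+y-1)^2+2xy$. So $\min\{x^2,(x-1)^2\}\le2(x+y-1)^2+2xy$ in both cases. Average over the diagonal.

\section{Proof of Lemma \ref{lem:enc}}\label{app:enc}
A \emph{reflection} is a symmetric operator whose square is $I$. A \emph{constraint} on a finite set of reflections requires that they commute and that their joint eigenvalues lie in a given nonempty set of sign vectors. Constraints can express commutation. They can also state that a reflection is a given Boolean function of commuting reflections, such as their product. We translate the equations into constraints, and then the constraints into frames. The devices are adapted from the magic square \cite{Mermin}, from Slofstra's encoding of conjugacy relations \cite{Slofstra}, and from linear combinations of unitaries \cite{CW}.

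\emph{Unknowns.} Represent a projection as $(I+x)/2$ and a contraction as $(x_1x_2+x_3x_4)/2$, using new reflections, which we call data. Every tuple of real matrices of the declared types has this form after tensoring with $I_2$. Indeed, for $|t|\le 1$ the matrix $tI_2$ is the mean of two rotations, so the singular value decomposition writes a doubled contraction as the mean of two orthogonal matrices. Every orthogonal matrix is a product of two reflections.

\emph{Anticommuting pairs.} Take four new reflections $a,b,d,e$. Require the pairs $(a,b)$, $(d,e)$, $(a,d)$, $(b,e)$, $(ab,de)$ and $(ad,be)$ to commute, and require $(ad)(be)=-(ab)(de)$. With new reflections for the products, these are constraints, and they imply $bd=-db$. They are solved on $\mathbb{R}^4$ by $a=X_0\otimes I$, $b=I\otimes X_0$, $d=I\otimes Z_0$, $e=Z_0\otimes I$, where $X_0,Z_0$ are the real Pauli matrices. We may thus introduce an anticommuting pair $(X,Z)=(b,d)$ and require it to commute with any chosen earlier reflections. Matrix solutions extend by tensoring with $\mathbb{R}^4$.

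\emph{Selection.} Let $E_1,\dots,E_r$ be the joint eigenprojections of some commuting reflections, and let $x_1,\dots,x_r$ be reflections that commute with these. The relation $\Delta=\sum_iE_ix_i$ is expressed by new reflections $y_i$ and the constraints
\[
y_i=E_ix_i+I-E_i,\qquad y_i=E_i\Delta+I-E_i .
\]
The $x_i$ need not commute with each other.

\emph{Conjugation.} To express $z=xyx$, introduce an anticommuting pair $(X,Z)$ that commutes with $x,y,z$. Let $E_\pm=(I\pm Z)/2$ and $\Delta=E_+y+E_-z$, and require $Xx$ to commute with $\Delta$. We have $(Xx)\Delta(Xx)=E_-xyx+E_+xzx$, and conjugation by $X$ exchanges $E_+$ and $E_-$. So the requirement is equivalent to $z=xyx$.

\emph{Equations.} After clearing denominators, doubling, and adding pairs of terms $I,-I$, each equation takes the form
\[
\sum_{i=1}^{r}x_{i1}x_{i2}\cdots x_{ik}=0,\qquad r=2^q,
\]
where each $x_{ij}$ is a data reflection or $\pm I$. Introduce $q$ anticommuting pairs $(X_t,Z_t)$, each commuting with the data and with the other pairs. They generate the algebra of $r\times r$ matrices. Let $E_i$ be the joint eigenprojections of the $Z_t$, and put
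\[
\Delta_j=\sum_iE_ix_{ij},\qquad\Delta=\Delta_1\cdots\Delta_k,\qquad\Pi=\prod_t\frac{I+X_t}2,\qquad\Pi'=\Delta\Pi\Delta^\dagger .
\]
The reflections $\Delta_j$ come from selection, $2\Pi-I$ is a Boolean function of the $X_t$, and $2\Pi'-I$ comes from $k$ conjugations. Since $\Pi E_i\Pi=\Pi/r$,
\[
\Pi\Pi'\Delta=\Pi\Delta\Pi=\Pi\otimes\frac1r\sum_ix_{i1}\cdots x_{ik}.
\]
So the equation is equivalent to the final constraint $\Pi\Pi'=0$. A matrix solution with error $\eta$ extends to one that satisfies every other constraint exactly and has $\|\Pi\Pi'\|_2=O(\eta)$.

\emph{Frames.} Let $\cV$ contain elements $(x,+)$ and $(x,-)$ for each reflection $x$, and an element $(\Gamma,\omega)$ for each constraint $\Gamma$ and each sign vector $\omega$ that it allows. The frames are
\[
\{(x,+),(x,-)\},\qquad\{(\Gamma,\omega)\}_\omega,\qquad\{(x,\mp)\}\cup\{(\Gamma,\omega):\omega_x=\pm\}\quad(x\text{ in }\Gamma).
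\]
The first two kinds partition $\cV$. The frames of $x$ and $\Gamma$ can be exchanged for the two corresponding frames of the third kind. So this is a frame system.

Projections that sum to $I$ are mutually orthogonal. The frame equations therefore say that $x=2P_{(x,+)}-I$ equals $\sum_\omega\omega_xP_{(\Gamma,\omega)}$ for every $\Gamma$ containing $x$. Hence all constraints hold, which proves (a). For (b), assign to $(x,\pm)$ the eigenprojections of $x$, and to $(\Gamma,\omega)$ the joint eigenprojections of the reflections in $\Gamma$. For a final constraint, use the joint eigenprojections of $\Pi$ and of the perturbation of $\Pi'$ given by Lemma \ref{lem:round}(b). All frame errors are then $O(\eta)$. The data have only been tensored with identity matrices, so their normalized traces are unchanged.

\begin{thebibliography}{99}
\bibitem{Ozarow} L. Ozarow, ``On a source-coding problem with two channels and three receivers,'' \emph{Bell Syst. Tech. J.}, vol. 59, 1980.
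\bibitem{EGC} A. El Gamal and T. M. Cover, ``Achievable rates for multiple descriptions,'' \emph{IEEE Trans. Inf. Theory}, vol. 28, 1982.
\bibitem{WV} H. Wang and P. Viswanath, ``Vector Gaussian multiple description with individual and central receivers,'' \emph{IEEE Trans. Inf. Theory}, vol. 53, 2007.
\bibitem{Chen} J. Chen, ``Rate region of Gaussian multiple description coding with individual and central distortion constraints,'' \emph{IEEE Trans. Inf. Theory}, vol. 55, 2009.
\bibitem{XCW} Y. Xu, J. Chen, and Q. Wang, ``The sum rate of vector Gaussian multiple description coding with tree-structured covariance distortion constraints,'' \emph{IEEE Trans. Inf. Theory}, vol. 63, 2017.
\bibitem{TMD} C. Tian, S. Mohajer, and S. N. Diggavi, ``Approximating the Gaussian multiple description rate region under symmetric distortion constraints,'' arXiv:0810.3631.
\bibitem{VKG} R. Venkataramani, G. Kramer, and V. K. Goyal, ``Multiple description coding with many channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 49, 2003.
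\bibitem{PPR} R. Puri, S. S. Pradhan, and K. Ramchandran, ``$n$-channel symmetric multiple descriptions, part II,'' \emph{IEEE Trans. Inf. Theory}, vol. 51, 2005.
\bibitem{TC} C. Tian and J. Chen, ``New coding schemes for the symmetric $K$-description problem,'' \emph{IEEE Trans. Inf. Theory}, vol. 56, 2010.
\bibitem{SP} F. Shirani and S. S. Pradhan, ``An achievable rate-distortion region for multiple descriptions source coding based on coset codes,'' arXiv:1602.01911.
\bibitem{BCL} C. Brolin, J. Chen, and Y. Liu, ``On the tightness of the Zhang--Berger region for two-description coding,'' arXiv:2612.16425.
\bibitem{SWV} R. Soundararajan, A. B. Wagner, and S. Vishwanath, ``On the vacationing CEO problem: Achievable rates and outer bounds,'' arXiv:1001.0793.
\bibitem{CB} J. Chen and T. Berger, ``Robust distributed source coding,'' \emph{IEEE Trans. Inf. Theory}, vol. 54, 2008.
\bibitem{Li} C. T. Li, ``Undecidability of network coding, conditional information inequalities, and conditional independence implication,'' \emph{IEEE Trans. Inf. Theory}, vol. 69, 2023.
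\bibitem{JNVWY} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, ``$\mathrm{MIP}^*=\mathrm{RE}$,'' arXiv:2001.04383.
\bibitem{CM} E. Culf and K. Mastel, ``RE-completeness of entangled constraint satisfaction problems,'' arXiv:2410.21223.
\bibitem{Harris} S. J. Harris, ``Approximate quantum 3-colorings of graphs and the quantum Max 3-Cut problem,'' arXiv:2412.19405.
\bibitem{FMS} H. Fu, C. A. Miller, and W. Slofstra, ``The membership problem for constant-sized quantum correlations is undecidable,'' arXiv:2101.11087.
\bibitem{Talagrand} M. Talagrand, ``Transportation cost for Gaussian and other product measures,'' \emph{Geom. Funct. Anal.}, vol. 6, 1996.
\bibitem{GSV} D. Guo, S. Shamai, and S. Verd\'u, ``Mutual information and minimum mean-square error in Gaussian channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 51, 2005.
\bibitem{PW} Y. Polyanskiy and Y. Wu, ``Wasserstein continuity of entropy and outer bounds for interference channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 62, 2016.
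\bibitem{Hu} Y. Hu, ``It\^o--Wiener chaos expansion with exact residual and correlation, variance inequalities,'' \emph{J. Theoret. Probab.}, vol. 10, 1997.
\bibitem{NPA} M. Navascu\'es, S. Pironio, and A. Ac\'in, ``A convergent hierarchy of semidefinite programs characterizing the set of quantum correlations,'' \emph{New J. Phys.}, vol. 10, 2008.
\bibitem{Mermin} N. D. Mermin, ``Simple unified form for the major no-hidden-variables theorems,'' \emph{Phys. Rev. Lett.}, vol. 65, 1990.
\bibitem{Slofstra} W. Slofstra, ``The set of quantum correlations is not closed,'' \emph{Forum Math. Pi}, vol. 7, 2019.
\bibitem{CW} A. M. Childs and N. Wiebe, ``Hamiltonian simulation using linear combinations of unitary operations,'' \emph{Quantum Inf. Comput.}, vol. 12, 2012.
\end{thebibliography}

\end{document}
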